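\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Cl}{\mathrm{Cl}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{On maximal subgroups of the R. Thompson group $F$ and the Andrews--Curtis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isomorphism classes of finitely generated maximal subgroups of infinite index in the R. Thompson group $F$ which act minimally on $(0,1)$. We prove that such a subgroup, as an abstract group, determines a finite simply connected $2$-complex up to $3$-deformation, and that every such complex occurs. For every presentation $P$ of the trivial group we construct a maximal subgroup $M(P)<F$ of type $F_\infty$. If $P$ and $Q$ are balanced, then $M(P)\cong M(Q)$ if and only if $P$ and $Q$ are stably Andrews--Curtis equivalent. Hence the stable Andrews--Curtis conjecture holds if and only if all these subgroups are isomorphic. We also show that no algorithm decides whether the subgroup of $F$ defined by a finite automaton is finitely generated, or whether it is isomorphic to a given Higman--Thompson group.
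\end{abstract}

\tableofcontents

\section{Introduction}

The R. Thompson group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many break points, all dyadic, and with slopes in $2^{\Z}$. It is finitely presented and all its proper quotients are Abelian \cite{CFP}. Its subgroups are much harder to describe than its quotients, even the maximal ones. Savchuk \cite{Sav} showed that the stabilizer of a point of $(0,1)$ is maximal, and Golan and Sapir \cite{GS1} found a maximal subgroup of infinite index which fixes no point. In \cite{GS2} they showed that point stabilizers fall into three isomorphism classes. Only four isomorphism classes of maximal subgroups of infinite index were known at that time, and they asked how many there are.

Since then Golan has proved that every maximal subgroup of infinite index is closed, that there are infinitely many isomorphism classes of them \cite{G22}, and that the finitely generated ones are of type $F_\infty$ \cite{G26b}. In \cite{G26a} she found a maximal subgroup of infinite index isomorphic to $F$, and showed that all known examples acting minimally on $(0,1)$ are isomorphic to Higman--Thompson groups $F_n$. This led her to the following problem \cite[Problem 1.4]{G26a}.

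\begin{Problem}\label{p:main}
Describe the isomorphism types of the maximal subgroups of infinite index in $F$. Are those which act minimally all isomorphic to Higman--Thompson groups?
\end{Problem}

We show that, already for finitely generated subgroups, the classification asked for in Problem \ref{p:main} contains the Andrews--Curtis problem.

The \emph{Andrews--Curtis moves} on a finite presentation replace a relator by its inverse, by a conjugate, or by its product with another relator. Two presentations are \emph{AC-equivalent} if they are connected by these moves, by reordering generators and relators, and by adding or deleting a new generator $y$ together with the relator $y$. Relators equal to $1$ are allowed. A presentation is \emph{balanced} if it has as many relators as generators. The \emph{stable Andrews--Curtis conjecture} says that all balanced presentations of the trivial group are AC-equivalent. It goes back to \cite{AC} and is open; see \cite{Lack} for recent work. AC-classes of presentations of the trivial group correspond to $3$-deformation classes of finite simply connected $2$-complexes (Section \ref{ss:ac}).

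The Stallings core \cite{GS1} of a finitely generated subgroup of $F$ is a finite $2$-complex with two distinguished vertices. Removing these vertices, and the edges and cells that meet them, leaves the \emph{inner core}. The core depends on how the subgroup sits in $F$, and isomorphic subgroups can have very different cores. Our main results are collected in the next theorem.

\begin{Theorem}\label{t:main}
\leavevmode
\begin{enumerate}
\item (Corollary \ref{c:inv}) Let $M$ be a finitely generated maximal subgroup of infinite index in $F$ which acts minimally on $(0,1)$. The inner core of $M$ is simply connected, and its $3$-deformation class depends only on the isomorphism type of $M$.
\item (Theorem \ref{t:max}) From a finite presentation $P$ of the trivial group one can compute an automaton defining such a subgroup $M(P)$, of type $F_\infty$, whose inner core is $3$-deformation equivalent to the complex of $P$.
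\item (Theorem \ref{t:bal}) If $P$ and $Q$ are balanced presentations of the trivial group, then $M(P)\cong M(Q)$ if and only if $P$ and $Q$ are AC-equivalent.
\item (Theorem \ref{t:Fn}) Let $n\ge5$. Then $M(P)\cong F_n$ if and only if $P$ is AC-equivalent to the presentation $\la z\mid z,1,\dots,1\ra$ with $n-1$ relators.
\end{enumerate}
\end{Theorem}

Thus the group $M(P)$ is a complete invariant of the AC-class of a balanced presentation $P$ of the trivial group.

\begin{Corollary}\label{c:ac}
The stable Andrews--Curtis conjecture is true if and only if the maximal subgroups $M(P)$, for $P$ a balanced presentation of the trivial group, are all isomorphic. An algorithm deciding isomorphism of finitely generated maximal subgroups of $F$, given by automata, would decide AC-equivalence of such presentations.
\end{Corollary}

For stabilizers of finite sets, \cite{GS2} gives a simple criterion for finite generation and shows that the isomorphism type depends only on a finite word. These stabilizers are closed subgroups, and for finite sets of rational numbers they are defined by finite automata. We show (Theorem \ref{t:und}) that for general finite automata both finite generation and isomorphism are undecidable.

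\begin{Remark}
We neither prove nor disprove the Andrews--Curtis conjecture, and we do not classify all maximal subgroups. In fact the invariant in part 1 of Theorem \ref{t:main} is not complete on all of them. The subgroup $M(\la z\mid z\ra)$ has the same invariant as $F$, but it is not isomorphic to any Higman--Thompson group (Proposition \ref{p:notF}).
\end{Remark}

\begin{Remark}
Parts 1 and 3 are an ordered, non-commutative counterpart of the classification of shifts of finite type and their groupoids by Franks \cite{Franks} and Matsumoto and Matui \cite{MM}. There the invariants come from a matrix up to row and column operations. Here the order on the interval turns the matrix into a presentation. The proof of part 1 applies Stallings foldings \cite{St} to band complexes of the kind used in the Rips machine \cite{BF}. The isomorphisms in parts 3 and 4 come from the Tietze transformations of Guba and Sapir \cite{GuS06}. Group presentations were first encoded in closed subgroups of $F$ by Golan and Sapir \cite{GS3}, in order to obtain an undecidable conjugacy problem.
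\end{Remark}

Section \ref{s:open} contains some open problems.

\section{Preliminaries on $F$}

\subsection{Branches and closed subgroups}

Let $D$ be the set of dyadic numbers in $(0,1)$. For a finite binary word $u$, let $[u]$ be the interval of numbers whose binary expansion starts with $u$. An element of $F$ \emph{has the pair of branches} $u\to v$ if it maps $[u]$ linearly onto $[v]$. A \emph{tree-diagram} of $f\in F$ is a pair of finite binary trees whose leaves, taken from left to right, form pairs of branches of $f$. A binary word is \emph{inner} if it contains both digits.

The \emph{closure} $\Cl(H)$ of a subgroup $H\le F$ consists of the elements of $F$ which agree piecewise with elements of $H$. The subgroup is \emph{closed} if $H=\Cl(H)$. The map $F\to\Z^2$ recording the slopes at $0$ and $1$ has kernel $[F,F]$, and every subgroup of finite index contains $[F,F]$.

\begin{Theorem}[{Golan \cite[Theorem 1.3]{G22}}]\label{t:gen}
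If $H\le F$, $H[F,F]=F$ and $[F,F]\le\Cl(H)$, then $H=F$.
\end{Theorem}

A group of increasing homeomorphisms of $(0,1)$ is \emph{locally moving} if, for every open interval $J$, its elements supported in $J$ have no common fixed point in $J$. Such a group acts minimally.

\begin{Theorem}[Rubin, McCleary; see \cite{MR,BMRT}]\label{t:rubin}
Every isomorphism between locally moving groups is conjugation by a homeomorphism of $(0,1)$.
\end{Theorem}

\subsection{Directed $2$-complexes}

A \emph{directed $2$-complex} $\K$ is a directed graph together with a set of \emph{cells} $p=q$, where $p$ and $q$ are nonempty directed paths with the same endpoints. Unless we say otherwise, paths are directed and nonempty. We write $p\simeq q$ if $q$ is obtained from $p$ by repeatedly replacing one side of a cell by the other side. The word \emph{homotopic} refers to the underlying topological complex, and is weaker than $\simeq$. Each path $w$ has a \emph{diagram group} $\mathcal D(\K,w)$ \cite{GuS97,GuS06}. For example, $F_n=\mathcal D(\la x\mid x=x^n\ra,x)$.

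\begin{Theorem}[{Guba, Sapir \cite[Theorems 4.1 and 9.3]{GuS06}}]\label{t:GuS}
The isomorphism type of $\mathcal D(\K,w)$ depends only on the $\simeq$-class of $w$. It is not changed by the following operations.
\begin{enumerate}
\item[\rm(T1)] Add a new edge $e$ and a cell $e=p$, where $p$ is an old path.
\item[\rm(T2)] Replace a side $p$ of a cell by a path $p'$ such that $p\simeq p'$ in the complex without that cell.
\end{enumerate}
If $\K$ is finite and has finitely many $\simeq$-classes of paths, then $\mathcal D(\K,w)$ is of type $F_\infty$.
\end{Theorem}

We call a finite complex $\K$ with a distinguished edge $s$ from $\alpha$ to $\omega$ \emph{tree-like} if the following conditions hold.
\begin{itemize}
\item There is exactly one cell $a=\sigma(a)$ for every edge $a$, there are no other cells, and $|\sigma(a)|\ge2$. An \emph{expansion} of a path is the result of finitely many replacements $a\to\sigma(a)$.
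\item Every edge occurs in an expansion of $s$. No edge enters $\alpha$ or leaves $\omega$.
\end{itemize}
Since replacements of different edges commute, $p\simeq q$ holds if and only if $p$ and $q$ have a common expansion. Vertices other than $\alpha,\omega$ are \emph{inner}, and so are the edges between them. The inner vertices, the inner edges and their cells form a subcomplex $\K^\circ$.

We label binary words by paths of $\K$. The empty word has label $s$. If $u$ has label $pa$, where $p$ is a path and $a$ is an edge, then $u0$ and $u1$ have labels $p$ and $a$. If $u$ is labelled by a single edge $a$, then $u0$ and $u1$ are labelled as if the label of $u$ were $\sigma(a)$. If $u$ has label $p$, we write $p\cdot w$ for the label of $uw$. Only finitely many labels occur, so this is a finite automaton. The leaves of a finite binary tree spell an expansion of $s$, and in this way every point of $D$ is labelled by an inner vertex.

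Let $F(\K)$ be the set of elements of $F$ having a tree-diagram in which corresponding leaves have equal labels. It is a closed subgroup of $F$. Reduced diagrams over $\K$ are pairs of expansions, and $F(\K)\cong\mathcal D(\K,s)$; see \cite{GS3}.

\begin{Definition}
A tree-like complex is \emph{transitive} if there is a path from every inner vertex to every inner vertex, and $p\simeq q$ for all paths $p,q$ with the same endpoints.
\end{Definition}

\begin{Lemma}\label{l:trans}
Let $\K$ be transitive and $H=F(\K)$. Then $\K^\circ$ is simply connected, $H$ is of type $F_\infty$, and the following hold.
\begin{enumerate}
\item If inner words $u,v$ have the same label, then some element of $H$ has the pair of branches $u\to v$.
\item The orbits of $H$ on $D$ are the sets of points with a given label. The group $H$ is locally moving.
\item The group of germs at $x\in(0,1)$ of the stabilizer of $x$ in $H$ is non-cyclic if and only if $x\in D$.
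\end{enumerate}
\end{Lemma}

\begin{proof}
Every directed loop $p$ satisfies $p\simeq pp$, and every inner edge lies on such a loop. So $\K^\circ$ is simply connected. Type $F_\infty$ follows from Theorem \ref{t:GuS}.

Take two intervals with dyadic endpoints whose corresponding endpoints have the same labels; here $0$ and $1$ have labels $\alpha$ and $\omega$. They are spelled by paths with the same endpoints. A common expansion gives a piecewise linear map between the intervals which preserves the labels of the pieces. Concatenating such maps proves (1). It also shows that $H$ takes an increasing tuple in $D$ to any other increasing tuple with the same labels.

Every inner edge is $\simeq$ to a path through any given inner vertex, so the points with a given label are dense. Given $x$ in an open interval $J$, choose points $a<b<x<b'<c$ of $D\cap J$ such that $b$ and $b'$ have the same label. Some element of $H$ supported in $[a,c]$ takes $b$ to $b'$, and so moves $x$. This proves (2).

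If $x\notin D$, a germ at $x$ is determined by its slope. If $x\in D$, take an inner word $u$ such that $x$ is the left endpoint of $[u]$. Two of the words $u0^i$ have the same label. By (1) and closedness, $H$ has an element which is trivial to the left of $x$ and has a non-trivial germ to the right. The same holds with the sides exchanged, which gives (3).
\end{proof}

\subsection{Andrews--Curtis equivalence}\label{ss:ac}

Two finite $2$-complexes are \emph{$3$-deformation equivalent} if they are connected by elementary expansions and collapses of dimension at most $3$. The following operations are $3$-deformations.
\begin{enumerate}
\item[(D1)] Replace the attaching loop of a cell by a loop which is freely homotopic to it in the complex without that cell.
\item[(D2)] Add or remove an edge together with a cell which passes over it exactly once.
\end{enumerate}
By a theorem of Wright \cite{Wr} (see also \cite{HM}), two connected complexes are $3$-deformation equivalent if and only if their presentations are connected by the operations defining AC-equivalence and by automorphisms of the free group.

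We write presentations as $P=\la y_0,\dots,y_k\mid r_0,\dots,r_l\ra$. We assume that there is at least one generator, which costs nothing since one can always add one. Let $\approx$ be the equivalence relation generated by the following two moves.
\begin{enumerate}
\item[(E1)] Replace a relator by a word congruent to it modulo the normal closure of the other relators.
\item[(E2)] Add a last generator $y_{k+1}$, and insert the relator $y_{k+1}\iv$ after $r_k$.
\end{enumerate}
Both moves preserve the AC-class. Let $P^-$ be $P$ with $r_0$ inverted. Clearly $P\approx Q$ implies $P^-\approx Q^-$.

\begin{Lemma}\label{l:even}
Let $P,Q$ be presentations of the trivial group whose complexes are $3$-deformation equivalent. Then $P\approx Q$ or $P\approx Q^-$. In particular, $P$ and $Q$ are AC-equivalent. If $Q$ has a relator equal to $1$, then $Q\approx Q^-$.
\end{Lemma}

\begin{proof}
It suffices to consider the case when $Q$ is obtained from $P$ by one operation. Multiplying a relator by another relator is (E1). Three moves (E1) give
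$$(r_i,r_j)\to(r_ir_j,r_j)\to(r_ir_j,r_i\iv)\to(r_j,r_i\iv).$$
Doing this twice inverts two relators. So inverting any one relator, or transposing two relators, gives a presentation which is $\approx P^-$. This also proves the last assertion, and it handles the addition of a last generator $y$ with relator $y$.

To conjugate $r_i$ by a word $g$, add a generator $y$ with relator $y\iv$. The old relators normally generate $g$. So (E1) gives
$$(r_i,y\iv)\to(yr_iy\iv,y\iv)\to(yr_iy\iv,(yg)\iv)\to(g\iv r_ig,(yg)\iv)\to(g\iv r_ig,y\iv).$$
Now remove $y$.

Finally let $Q=\la y\mid\theta(r)\ra$, where $\theta$ is an automorphism of the free group, for example a permutation of the generators. Add new generators $y_0',\dots,y_k'$ to $P$. By (E1) their relators can be changed to $y_j'\,\theta\iv(y_j)\iv$. Modulo these, $r_i$ is equal to the word $\theta(r_i)$ written in the letters $y'$, and we replace it by that word. These words kill all $y_j'$. So the other relators can be changed to $\theta\iv(y_j)\iv$, and then to $y_j$ by Nielsen moves on the relators. The same procedure, applied to $Q$ and the identity automorphism, gives the same presentation. Only the operations already treated were used.
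\end{proof}

\section{The $2$-complex of a subgroup}

In this section $\K$ is a transitive complex and $H=F(\K)$. We recover $\K^\circ$, up to $3$-deformation, from the action of $H$ on $(0,1)$.

\subsection{Bases}

Let $C$ be the interval $(0,1)$ with every $p\in D$ replaced by two points $p^-<p^+$. In other words, $C$ is the space of non-constant binary sequences, and $H$ acts on it. An \emph{arc} is an interval $[p,q]$ with $p<q$ in $D$. We also regard it as the compact open subset $[p^+,q^-]$ of $C$.

A \emph{band system} $\Gamma$ consists of a finite disjoint union $X$ of copies of arcs, called \emph{base arcs}, and a finite family of \emph{bands}. A band is the restriction of an element of $H$, viewed as a map from a subarc of a base arc onto a subarc of a base arc. These two subarcs are its \emph{ends}. A band may be used in either direction.

There are two graphs associated with $\Gamma$. In both of them every band $b$ gives an edge from $x$ to $b(x)$, for each vertex $x$ in its domain. The vertices of the graph $\widehat\Gamma$ are the points of $X$, with the base arcs regarded as subsets of $C$. The vertices of the graph $\Lambda(\Gamma)$ are the dyadic points of $X$, not doubled. The two extreme edges of $\Lambda(\Gamma)$ given by a band are its \emph{sides}. Paths in these two graphs need not be directed and may be empty. A path from $x$ to $y$ in $\widehat\Gamma$ defines the germ of an element of $H$ taking $x$ to $y$.

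\begin{Definition}
A band system is a \emph{basis} if $X$ meets every $H$-orbit in $C$, and for all vertices $x,y$ of $\widehat\Gamma$ every germ of $H$ taking $x$ to $y$ is defined by exactly one reduced path from $x$ to $y$.
\end{Definition}

A \emph{frame} of a basis $\Gamma$ is a finite subgraph $c$ of $\Lambda(\Gamma)$ which contains the endpoints of all base arcs and the sides of all bands, and is a deformation retract of $\Lambda(\Gamma)$. The last condition says that $\Lambda(\Gamma)$ is obtained from $c$ by attaching trees.

The vertices of $c$ divide the base arcs into \emph{segments}, and the edges of $c$ divide the bands into \emph{strips}. Each end of a strip is a union of segments. We define a finite $2$-complex $K(\Gamma,c)$ as follows.
\begin{itemize}
\item The vertices are the $H$-orbits in $D$.
\item Each segment gives an edge joining the orbits of its endpoints.
\item Each strip gives a cell, bounded by the two paths read along its ends.
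\end{itemize}

\begin{Lemma}\label{l:frame}
Every basis has a frame, and the $3$-deformation class $[\Gamma]$ of $K(\Gamma,c)$ does not depend on the frame $c$.
\end{Lemma}

\begin{proof}
Consider the part of $\widehat\Gamma$ spanned by the points of the form $p^+$. It has one component for each orbit in $D$. The fundamental group of a component is a group of one-sided germs, so it is cyclic. The graph $\Lambda(\Gamma)$ is obtained from this part by adding finitely many vertices and edges, namely the right endpoints of base arcs and the right sides of bands. So $\Lambda(\Gamma)$ has finitely many components and finite first Betti number. Hence every finite subgraph lies in a frame.

It remains to compare $c$ with a frame $c'$ obtained by adding one edge, from a vertex $q$ of $c$ to a new vertex $p$. The point $p$ divides a segment $e$ into $e_1e_2$, and the new edge divides a strip into two halves. In $K(\Gamma,c')$ replace the pair of edges $e_1,e_2$ by the pair $e_1$ and $e=e_1e_2$; this is done by (D1) and (D2). One end of the left half of the strip consists of old segments followed by $e_1$. Its other end stops at $q$, and so consists of old segments. Thus the cell of the left half passes over $e_1$ exactly once. By (D1) we can replace the cell of the right half by the cell of the undivided strip. Removing $e_1$ and the left half by (D2), we get $K(\Gamma,c)$.
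\end{proof}

\subsection{Moves on bases}

We use the following moves and their inverses.
\begin{enumerate}
\item[(M1)] Cut a band into two bands, by cutting its ends at corresponding dyadic points.
\item[(M2)] Cut a base arc into two at a dyadic point which is not interior to an end of a band.
\item[(M3)] Add a new base arc $I$ and a band from $I$ onto a subarc of an old base arc.
\item[(M4)] If $b\ne b'$ are bands and the image of $b'$ lies in the domain of $b$, replace $b'$ by the composition of $b'$ and $b$. We say that $b'$ \emph{slides} over $b$.
\end{enumerate}

\begin{Lemma}\label{l:moves}
These moves take bases to bases and preserve $[\Gamma]$.
\end{Lemma}

\begin{proof}
Moves (M1) and (M2) do not change $\widehat\Gamma$. Move (M3) adds hanging edges, and (M4) slides edges over other edges. So bases go to bases.

For (M1) and (M2), choose a frame containing the edge or the vertex at which we cut. Its preimage is a frame of the new basis, and the complex does not change. For (M3), choose a frame containing the endpoints of the image of $I$, and add to it the two sides of the new band. The complex changes by (D2).

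For (M4), take a frame $c$. For each edge of $c$ given by $b'$, add to $c$ the edge of $b$ over which it slides, if that edge is not already there. These are hanging edges, so $c$ is still a frame. Let $c'$ be obtained from $c$ by sliding its $b'$-edges. The slide is a homotopy equivalence between the two graphs $\Lambda$ which restricts to a homotopy equivalence between $c'$ and $c$. So $c'$ is a frame of the new basis. The two complexes have the same edges. In each strip of $b'$, one end is replaced by its image under $b$, and the old and new ends are the two ends of a union of strips of $b$. So the complexes differ by moves (D1).
\end{proof}

Using (M1) and (M2), we can cut the base arcs at any finite set of dyadic points. Using (M3) and (M4), we can \emph{subdivide} a band, that is, replace it by two bands passing through a new base arc.

\begin{Proposition}\label{p:nielsen}
If $\Gamma$ and $\Gamma_0$ are bases for $H$, then $[\Gamma]=[\Gamma_0]$.
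\end{Proposition}

\begin{proof}
Let $X$ and $X_0$ be the unions of the base arcs. Subdivide every band of $\Gamma_0$. Then its base arcs are divided into two \emph{colors}, and every band joins arcs of different colors.

A \emph{morphism} $\psi\colon\Gamma\to\Gamma_0$ maps each base arc of $\Gamma$ into a base arc of $\Gamma_0$ by an element of $H$, and carries each band of $\Gamma$ to a restriction of a band of $\Gamma_0$ or of its inverse. It induces a map of graphs $\widehat\Gamma\to\widehat\Gamma_0$, and a coloring of the base arcs of $\Gamma$.

\emph{Step 1: constructing a morphism.} Since $X_0$ meets every orbit and $X$ is compact, we can cut the base arcs of $\Gamma$ so that each is mapped into a base arc of $\Gamma_0$ by an element of $H$. Choose such maps $\psi$. Transported by $\psi$, a band of $\Gamma$ is given near each point by a path in $\widehat\Gamma_0$. Every vertex of $\widehat\Gamma_0$ lies on an edge, so this path can be taken to be nonempty, though perhaps not reduced. By compactness, after cutting the bands of $\Gamma$, each of them is given by one nonempty word in the bands of $\Gamma_0$. Subdividing it according to this word makes $\psi$ a morphism.

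\emph{Step 2: folding.} Call two distinct oriented edges of $\widehat\Gamma$ a \emph{foldable pair} if they have the same origin and the same image. Fix a color. We show how to remove all foldable pairs whose terminal vertices have that color.

Divide the arcs of $X_0$ of that color into \emph{pieces}, using the images of the endpoints of all base arcs and all ends of bands of $\Gamma$ of that color. Cut $\Gamma$ at the preimages of these points. Now every base arc of that color maps onto a piece, and every end of a band of that color is a whole base arc.

Suppose that a foldable pair with terminal vertices of that color lies in bands $b$ and $b'$. Their ends $I,I'$ of that color map onto the same piece, so $b$ and $b'$ have the same image. Their other ends lie in one base arc and have the same image, so these ends coincide. If $I=I'$, then the two edges have the same endpoints and define the same germ, which is impossible in a basis. Hence $I\ne I'$. Slide $b'$ over $b$, so that it becomes a band from $I$ onto $I'$. Slide all other ends of bands from $I'$ to $I$ over this band, and remove $I'$ by the inverse of (M3). The effect is to identify $I'$ with $I$ and $b'$ with $b$.

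The morphism $\psi$ descends to the new basis, the properties arranged above persist, and the number of base arcs drops. So after finitely many such folds no foldable pair with terminal vertices of that color is left. A \emph{round} consists of doing this for one color and then for the other. Every pair of edges which was foldable at the start of a round is identified at its end.

\emph{Step 3: termination.} The set $R$ of pairs $(x,y)$ of vertices of $\widehat\Gamma$ with $\psi(x)=\psi(y)$ is compact. For $(x,y)\in R$, let $\gamma(x,y)$ be the reduced path from $x$ to $y$ which defines the germ of $\psi$ at $x$ followed by the inverse of the germ of $\psi$ at $y$. The word in the bands read along $\gamma(x,y)$ is locally constant on $R$. So the lengths of these paths have a maximum $N$.

If $x\ne y$, then $\psi(\gamma(x,y))$ is a nonempty closed path defining the trivial germ, so it is not reduced. Thus $\gamma(x,y)$ contains two consecutive edges which, oriented away from their common vertex, form a foldable pair. After a round, the image of $\gamma(x,y)$ has a backtrack. Every pair in the new set $R$ comes from a pair in the old one. Hence each round decreases $N$, and after finitely many rounds $\psi$ is injective on vertices. It is then injective on edges as well, because distinct edges with the same endpoints define distinct germs.

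\emph{Step 4: pruning.} Now $\widehat\Gamma$ is a subgraph of $\widehat\Gamma_0$. Since both systems are bases, it meets every component and contains every reduced path between two of its vertices. So $\widehat\Gamma_0$ is obtained from $\widehat\Gamma$ by attaching trees. The vertices within a given distance of $\widehat\Gamma$ form a compact open set. By compactness, the distance to $\widehat\Gamma$ is bounded.

If the maximal distance is positive, the vertices at that distance form a finite union of arcs and have valence one. After cutting, we remove them by inverses of (M3). Repeating this, we reach $\widehat\Gamma=\widehat\Gamma_0$. The two bases then become equal after cuts. Lemma \ref{l:moves} completes the proof.
\end{proof}

\subsection{The isomorphism type determines the complex}

\begin{Lemma}\label{l:basis}
The group $H=F(\K)$ has a basis $\Gamma_\K$ such that $[\Gamma_\K]$ is the class of $\K^\circ$.
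\end{Lemma}

\begin{proof}
For each inner edge $a$ choose an inner word $u$ with label $a$, and let the base arc $I_a$ be a copy of $[u]$. It is divided into dyadic intervals, one for each occurrence $o$ of an edge $b$ in $\sigma(a)$. For each occurrence take the band which maps its interval linearly onto $I_b$. By Lemma \ref{l:trans}(1), these maps are restrictions of elements of $H$, and the base arcs meet every orbit.

Exactly one edge of $\widehat\Gamma_\K$ leaves each vertex. Every germ of $H$ is the germ of a linear map between two small dyadic intervals labelled by the same edge. So it is defined by a path which first follows the edges forward and then backward. A nonempty reduced closed path is conjugate to a nonzero power of a directed cycle. Its germ has slope different from $1$, since going around a directed cycle maps a proper subinterval of some $I_a$ onto $I_a$. Hence $\Gamma_\K$ is a basis.

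Let $c$ consist of the sides of the bands and their endpoints. Exactly one edge of $\Lambda(\Gamma_\K)$ leaves each vertex outside $c$, these are all the edges outside $c$, and following them leads into $c$. So $c$ is a frame.

The edges of $K(\Gamma_\K,c)$ are the occurrences. Its cells are $o=\tilde\sigma(b)$, where $o$ is an occurrence of $b$ and $\tilde\sigma(b)$ is the sequence of occurrences in $\sigma(b)$. Add edges $b$ with cells $b=\tilde\sigma(b)$, change the old cells to $o=b$, and eliminate the edges $o$. These moves (D1) and (D2) give $\K^\circ$.
\end{proof}

\begin{Theorem}\label{t:inv}
Let $\K_1$ and $\K_2$ be transitive complexes. If $F(\K_1)\cong F(\K_2)$, then $\K_1^\circ$ and $\K_2^\circ$ are $3$-deformation equivalent.
\end{Theorem}

\begin{proof}
By Lemma \ref{l:trans}(2) and Theorem \ref{t:rubin}, some homeomorphism of $(0,1)$ conjugates $F(\K_2)$ to $F(\K_1)$. It preserves $D$ by Lemma \ref{l:trans}(3), and so it induces a homeomorphism of $C$. Bases, frames and their complexes are defined in terms of the action and the set $D$ only, and reversing the interval only reverses the edges of the complex. So $\Gamma_{\K_2}$ is carried to a basis for $F(\K_1)$ with the same class. Apply Proposition \ref{p:nielsen} and Lemma \ref{l:basis}.
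\end{proof}

\begin{Corollary}\label{c:inv}
Let $M$ be a finitely generated maximal subgroup of infinite index in $F$ which acts minimally on $(0,1)$. Then the inner core of $M$ is simply connected, and its $3$-deformation class depends only on the isomorphism type of $M$.
\end{Corollary}

\begin{proof}
We only need to recall why the core $\K$ of $M$ is transitive and $M=F(\K)$. The subgroup $M$ is closed, satisfies $M[F,F]=F$, and has a finite core in which every edge is the top of a cell \cite{G22,G26b}. So $\K$ is tree-like and $M=F(\K)$.

In any core, two paths from $\alpha$ to the same vertex are $\simeq$, and so are two paths from the same vertex to $\omega$ \cite{G16}. Indeed, this holds in each diagram and is preserved by foldings. For a minimal action, Golan \cite{G26b} shows that the number of $\simeq$-classes of paths between any two inner vertices equals the index of the image of $M$ in $\Z^2$ in the product of its two projections. Here this index is $1$.
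\end{proof}

\section{The subgroups $M(P)$}

\subsection{The complex of a presentation}\label{ss:constr}

Let
$$P=\la y_0,\dots,y_k\mid r_0,\dots,r_{k+V-1}\ra,\qquad V\ge1.$$
For the moment $P$ need not present the trivial group. Let $L$ be the least multiple of $V$ with $L\ge4$.

Take a graph with vertex set $\Z/V$, two edges $x_i,m_i$ from $i$ to $i+1$ for every $i$, and loops $t,y_1,\dots,y_k$ at $0$. Put
$$z_i=x_ix_{i+1}\cdots x_{i+V-1},\qquad z=z_0,\qquad u=x_0m_1x_2\cdots x_{L-1}.$$
A path is \emph{padded} if it begins and ends with $x$-edges, and every edge which is not an $x$-edge has $x$-edges on both sides.

We use Zimin words. Let $Z_0=t$, and let $Z_j$ be obtained from $Z_{j-1}$ by inserting $y_j$ before every letter and at the end. Thus $Z_1=y_1ty_1$ and $Z_2=y_2y_1y_2ty_2y_1y_2$. Let $\hat Z_k$ be $Z_k$ with every letter $a$ replaced by $uau$. The complex $\LL_0$ consists of our graph and the cells
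\begin{align}
x_i&=x_ix_{i+1}m_{i+2}x_{i+3}\cdots x_{i+L}\qquad(i\in\Z/V),\tag{R1}\\
m_0&=\hat Z_kx_0.\tag{R2}
\end{align}
In the fundamental groupoid, (R1) expresses the $m_i$ in terms of the $x$-edges, and (R2) then expresses $t$ in terms of the remaining edges. So $\pi_1(\LL_0,0)$ is free on $y_0=z,y_1,\dots,y_k$. We identify $\pi_1(\LL_0,i)$ with it by means of the path $x_0\cdots x_{i-1}$, for $0\le i<V$.

The next lemma lets us cancel letters although all paths are directed.

\begin{Lemma}\label{l:group}
Let $\LL$ be obtained from $\LL_0$ by adding any number of cells $a=W$, where $a$ is an edge and $W$ is padded. Then every element of the fundamental groupoid of $\LL$ is represented by a padded path, and homotopic padded paths are $\simeq$ in $\LL$. Moreover, the cells {\rm(R1)} alone imply $up\simeq p$ for padded $p$ starting at $0$, and $pu\simeq p$ for padded $p$ ending at $0$.
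\end{Lemma}

\begin{proof}
Let $S$ be the set of $\simeq$-classes of padded paths, with concatenation as a partial product. Apply (R1) to $x_i$, and then to the second letter of the result. This gives $x_i\in x_ix_{i+1}S$. Applying it instead to the next to last letter gives $x_i\in Sx_{i-1}x_i$; here we use $L\ge4$. By iteration,
$$x_i\in z_iS\cap Sz_{i+1},\qquad z_i=z_i^2g=hz_i^2\quad\text{for some }g,h\in S.$$
Put $\varepsilon_i=hz_i=hz_i^2g=z_ig$. Then $\varepsilon_iz_i=z_i=z_i\varepsilon_i$, and hence $\varepsilon_ix_i=x_i=x_i\varepsilon_{i+1}$. Since padded paths begin and end with $x$-edges, $S$ is a category with identities $\varepsilon_i$. In it each $z_i$ is invertible. So each $x_i$ has a right inverse and a left inverse, and is invertible. The cell (R1) with $i=-1$ says that $x_{-1}u=x_{-1}$, so $u=\varepsilon_0$. Only (R1) has been used so far, which proves the last assertion.

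For an edge $a$ from $i$ to $j$ put $\hat a=\varepsilon_ia\varepsilon_j\in S$. The class of a padded path $a_1\cdots a_n$ is $\hat a_1\cdots\hat a_n$, because each inserted identity is absorbed by a neighboring $x$-edge. By (R1) all $\hat m_i$ are invertible, and then by (R2) so is $\hat Z_k$. If a product $ABA$ in a monoid is invertible, then so are $A$ and $B$. By the form of Zimin words, all of $\hat t,\hat y_1,\dots,\hat y_k$ are invertible. So $S$ is a groupoid.

The map $a\mapsto\hat a$ respects every cell, since both sides of the cell are single edges or padded paths. So it defines a functor from the fundamental groupoid of $\LL$ to $S$. This functor is inverse to the obvious one.
\end{proof}

Call the edges
$$a_0=t,\qquad a_j=y_j\ \ (1\le j\le k),\qquad a_{k+i}=m_i\ \ (1\le i\le V-1)$$
\emph{adjustable}. By Lemma \ref{l:group} we can choose padded paths $W_j$ homotopic in $\LL_0$ to $r_ja_j$. Add the cells
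\begin{equation}
a_j=W_j\qquad(0\le j\le k+V-1).\tag{R3}
\end{equation}
Finally add vertices $\alpha,\omega$, edges $\ell\colon\alpha\to0$, $\rho\colon0\to\omega$, $s\colon\alpha\to\omega$, and cells
\begin{equation}
s=\ell\rho,\qquad \ell=\ell t,\qquad\rho=t\rho.\tag{R4}
\end{equation}
We denote the result by $\K(P)$. It is tree-like if all $W_j$ have length at least $2$.

\begin{Lemma}\label{l:KP}
The complex $\K(P)^\circ$ is $3$-deformation equivalent to the complex of $P$. Two paths in $\K(P)^\circ$ are $\simeq$ if and only if they are homotopic. If $P$ presents the trivial group and $\K(P)$ is tree-like, then $\K(P)$ is transitive.
\end{Lemma}

\begin{proof}
Eliminate the $m_i$ and $t$ using (R1) and (R2), and collapse the tree $x_0\cdots x_{V-2}$. The cells (R3) become the relators $r_j$. Every inner edge is $\simeq$ to a padded path, so the second assertion follows from Lemma \ref{l:group}. For the third, note that by (R4) every path starting at $\alpha$ is $\simeq$ to one starting with $\ell t$, and every path ending at $\omega$ is $\simeq$ to one ending with $t\rho$.
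\end{proof}

\subsection{Maximality}

We now choose the paths $W_j$ with more care. For the label $p$ of an inner word, let $\lambda(p)$ be the sequence of edges
$$\lambda(p)_n=p\cdot0^n1\qquad(n\ge0).$$
If $a$ is an inner edge and $\sigma(a)=b_1\cdots b_q$, then $\lambda(a)$ is $b_q,\dots,b_2$ followed by $\lambda(b_1)$. So $\lambda(x_i)$ is periodic with period $L$, and it contains exactly one $m$-edge, namely $m_{i+2}$, in each period. The sequence $\lambda(m_0)$ is eventually periodic. These sequences do not depend on the $W_j$. We require the following.

\begin{itemize}
\item[$(*)$] For every adjustable edge $a$ and every inner edge $b\ne a$ there is an edge $d_b$ such that, for every inner edge $d$, some $n$ satisfies $\lambda(a)_n=d$ and $\lambda(b)_n=d_b$.
\end{itemize}

This can be arranged as follows. If $b$ is adjustable, let $d_b=x_0$. Otherwise let $d_b$ be an edge occurring infinitely often in $\lambda(b)$. Choose a position $n$ for each triple $(a,b,d)$, with these positions large and far apart, and with $\lambda(b)_n=d_b$ whenever $b$ is not adjustable.

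The padded loops $z$ and $ztz$ have coprime lengths. So any two vertices are joined by padded paths of every sufficiently large length. Hence there are long padded paths $B_j$, ending where $a_j$ ends, which have the required edges at the chosen positions, counted from the end. Put $W_j=A_jB_j$, where the padded path $A_j$ is chosen by Lemma \ref{l:group} to give the right homotopy class. All these choices are effective, since $\pi_1(\LL_0)$ is free.

\begin{Definition}\label{d:M}
If $P$ is balanced and the matrix of exponent sums of the words $r_0\iv,\dots,r_k\iv$ has negative determinant, first replace $P$ by $P^-$. Then choose $\K(P)$ satisfying $(*)$, and put $M(P)=F(\K(P))$.
\end{Definition}

\begin{Theorem}\label{t:max}
If $P$ presents the trivial group, then $M=M(P)$ is a maximal subgroup of infinite index in $F$. It is of type $F_\infty$ and acts minimally on $(0,1)$. Its inner core is $3$-deformation equivalent to the complex of $P$.
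\end{Theorem}

\begin{proof}
By Lemmas \ref{l:KP} and \ref{l:trans}, $M$ is of type $F_\infty$ and locally moving. Once maximality is proved, the last assertion follows from Theorem \ref{t:inv}, applied to $\K(P)$ and the core.

The words $01$ and $10$ have label $t$, and $tt\simeq t$. So $M$ has an element with the pairs of branches $00\to0$ and $11\to11$, and also one with $00\to00$ and $11\to1$. Hence $M[F,F]=F$.

If an element of $M$ has a pair of branches with labels $p,q$, then $p\cdot w=q\cdot w$ for all sufficiently long $w$. This fails for $p=x_0$ and $q=x_0\cdot0$, since $\lambda(p)$ and $\lambda(q)$ differ in infinitely many places. So $M\ne F$. Therefore $M$ does not contain $[F,F]$, and it has infinite index.

Let $M\le G\le F$. For labels $p,q$ of inner words, write $p\sim q$ if $G$ has an element with a pair of inner branches labelled $p$ and $q$. By Lemma \ref{l:trans}(1) the choice of the two inner words does not matter, and $\sim$ is an equivalence relation. Clearly $p\sim q$ implies $p\cdot w\sim q\cdot w$. In particular it implies $\lambda(p)_n\sim\lambda(q)_n$ for all $n$.

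\emph{Case 1: no two distinct edges are equivalent.} Let $p\sim q$. Then $\lambda(p)=\lambda(q)$. For large $n$, the labels $p\cdot0^n$ and $q\cdot0^n$ have the form $x_i\cdot0^j$ with $0\le j<L$. Such a label is determined by its sequence $\lambda$, through the position and the index of the first $m$-edge. So $p\cdot0^n=q\cdot0^n$, and also $p\cdot0^j1=q\cdot0^j1$ for all $j<n$. Thus every pair of inner branches of an element of $G$ can be subdivided into pairs with equal labels. In a tree-diagram with more than one leaf, the two leftmost leaves have label $\ell$ and the two rightmost leaves have label $\rho$. Hence $G=M$.

\emph{Case 2: two distinct edges are equivalent.} We first show that some adjustable edge is equivalent to another edge. The edges which are not adjustable are $m_0$ and the $x_i$. If $x_i\sim x_j$ with $i\ne j$, then $m_{i+2}\sim m_{j+2}$, and one of these two edges is adjustable. If $x_i\sim m_0$, then $t$ is equivalent to another edge, since $t$ occurs in $\lambda(m_0)$ but not in $\lambda(x_i)$.

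By $(*)$, all inner edges now lie in one class $E$. Then $E\cdot1=E$, and $E\cdot0^{|\sigma(a)|-1}=E$ for every inner edge $a$. Let $d$ be the greatest common divisor of the numbers $|\sigma(a)|-1$. Length modulo $d$ defines a homomorphism $\pi_1(\K(P)^\circ)\to\Z/d$ taking $t$ to $1$. This fundamental group is trivial, so $d=1$ and $E\cdot0=E$.

Every label of an inner word has the form $a\cdot0^j$ for an inner edge $a$, so all these labels lie in $E$. Thus any two inner words form a pair of branches of an element of $G$, and $[F,F]\le\Cl(G)$. By Theorem \ref{t:gen}, $G=F$.
\end{proof}

\section{Isomorphism between the subgroups $M(P)$}

\subsection{Andrews--Curtis moves give isomorphisms}

Put $G(P)=\mathcal D(\K(P),s)$, where $\K(P)$ is as in Section \ref{ss:constr}, with any choice of the $W_j$.

\begin{Proposition}\label{p:iso}
The isomorphism type of $G(P)$ does not depend on the choice of the paths $W_j$. If $P\approx Q$, then $G(P)\cong G(Q)$.
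\end{Proposition}

\begin{proof}
Let $\LL$ be $\K(P)^\circ$ without the cell $a_j=W_j$. Its fundamental group is presented by the relators $r_i$ with $i\ne j$. Suppose that $r_j'$ is congruent to $r_j$ modulo these relators, and that $W_j'$ is a padded path representing $r_j'a_j$. Then $W_j$ and $W_j'$ are homotopic in $\LL$. By Lemma \ref{l:group}, $W_j\simeq W_j'$ in $\LL$. So (T2) replaces $W_j$ by $W_j'$. This proves independence of the choices and invariance under (E1).

For (E2), add to $\K(P)$ a loop $y_{k+1}$ at $0$ and the cell $y_{k+1}=u$, using (T1). This cell and (R1) give $uy_{k+1}u\simeq u$, and hence $\hat Z_{k+1}x_0\simeq\hat Z_kx_0$. So (T2) replaces the cell (R2) by $m_0=\hat Z_{k+1}x_0$. The result is $\K(P')$ for a presentation $P'$ with generators $y_0,\dots,y_{k+1}$. The relator of $P'$ belonging to the edge $y_{k+1}$ is $y_{k+1}\iv$, and its other relators are congruent to the old ones modulo $y_{k+1}$. So $P'$ differs by moves (E1) from the result of applying (E2) to $P$.
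\end{proof}

\begin{Theorem}\label{t:bal}
Let $P$ and $Q$ be presentations of the trivial group. If $M(P)\cong M(Q)$, then $P$ and $Q$ are AC-equivalent. The converse holds if $Q$ is balanced or has a relator equal to $1$.
\end{Theorem}

\begin{proof}
If $M(P)\cong M(Q)$, then the complexes of $P$ and $Q$ are $3$-deformation equivalent, by Theorem \ref{t:inv} and Lemma \ref{l:KP}. So $P$ and $Q$ are AC-equivalent by Lemma \ref{l:even}.

Conversely, let $P$ and $Q$ be AC-equivalent. Then $P\approx Q$ or $P\approx Q^-$. If $Q$ has a relator equal to $1$, then $P\approx Q$ in both cases. If $Q$ is balanced, then so is $P$, and after the replacement in Definition \ref{d:M} both determinants equal $1$. The determinant is preserved by (E1) and (E2), and it changes sign when $Q$ is replaced by $Q^-$. So again $P\approx Q$. Apply Proposition \ref{p:iso}.
\end{proof}

Corollary \ref{c:ac} follows at once.

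\subsection{The Higman--Thompson groups}

\begin{Theorem}\label{t:Fn}
Let $n\ge5$ and let $P$ present the trivial group. Then $M(P)\cong F_n$ if and only if $P$ is AC-equivalent to the presentation $S_n=\la z\mid z,1,\dots,1\ra$ with $n-1$ relators.
\end{Theorem}

\begin{proof}
By Theorem \ref{t:bal} it suffices to show that $M(S_n)\cong F_n$. By Proposition \ref{p:iso} we may replace $S_n$ by $\la z\mid z,z,\dots,z\ra$. Here $k=0$ and $L=V=n-1$. In the fundamental groupoid of $\LL_0$ we have $m_i=z_i\iv x_i$ and $t=z\iv$. So we may take the cells (R3) to be $t=u$ and $m_i=x_i$ for $i\ne0$.

By (T2), the cell $m_0=utux_0$ can be replaced by $m_0=x_0$. Now eliminate $t$ and the $m_i$ by (T2) and (T1). What remains is
$$x_i=x_ix_{i+1}\cdots x_{i+n-1},\qquad\ell=\ell z,\qquad\rho=z\rho,\qquad s=\ell\rho.$$
In a diagram, the index of an $x$-edge is determined by its position. So the group is the diagram group of
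$$\la x,\ell,\rho\mid x=x^n,\ \ell=\ell x^{n-1},\ \rho=x^{n-1}\rho\ra$$
with base $\ell\rho$.

On the other hand, mark the leftmost and rightmost edges in the $n$-ary tree-diagrams of $F_n$ by $\ell'$ and $\rho$. This represents $F_n$ by the same presentation, with $\ell'$ in place of $\ell$, and with base $\ell'x^{n-2}\rho$. Add an edge $\ell$ and the cell $\ell=\ell'x^{n-2}$. Change the cell of $\ell'$ to $\ell'=\ell x$, and then the cell of $\ell$ to $\ell=\ell x^{n-1}$. The base is $\simeq\ell\rho$, and removing $\ell'$ gives the presentation above.
\end{proof}

The inner core of $F$ is the dunce hat $x=x^2$, which is $3$-deformation equivalent to a point. So one might expect $M(\la z\mid z\ra)$ to be isomorphic to $F$. It is not.

We need a non-trivial element built from the cells (R1). By Lemma \ref{l:group}, these cells give $u\simeq uu$, that is, a label-preserving map from an interval spelled by $u$ onto one spelled by $uu$. Applying it again to the first or to the second factor gives two different maps onto $uuu$. Composing one with the inverse of the other gives a non-trivial diagram $\Delta\in\mathcal D(\K(P),u)$ which uses only (R1).

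\begin{Proposition}\label{p:notF}
If $P$ is a balanced presentation of the trivial group, then $M(P)$ is not isomorphic to any $F_n$, $n\ge2$.
\end{Proposition}

\begin{proof}
For $n\ge3$, the last presentation in the proof of Theorem \ref{t:Fn}, with the indices restored, is a transitive complex for $F_n$. Its inner part has Euler characteristic $n-1$, while $\K(P)^\circ$ has Euler characteristic $1$. By Theorem \ref{t:inv}, only $n=2$ needs to be excluded.

Let $Y$ be the set of midpoints of the intervals $[w]$ with label $t$. Both $Y$ and $D\setminus Y$ are dense. Every element of $M(P)$ changes $Y$ by a finite set. Since $x_0\simeq ux_0$ by (R1), every interval with label $x_0$ supports a non-trivial element of $M(P)$ built from $\Delta$. That element preserves $Y$, because it uses only (R1). If $M(P)\cong F$, then by Theorem \ref{t:rubin} and Lemma \ref{l:trans}(3) there is a set $Y'\subset D$ with the same properties with respect to $F$.

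Let $\chi(w)=1$ if the midpoint of $[01w]$ lies in $Y'$, and $\chi(w)=0$ otherwise. The group $F$ has elements with the pairs of branches $01\to010$ and $01\to011$. So there is $N$ such that $\chi(0w)=\chi(1w)=\chi(w)$ whenever $|w|\ge N$. Let $j$ be the least number such that, for $|w|\ge N$, the value $\chi(w)$ depends only on the last $j$ digits of $w$. Then $1\le j\le N$, since $Y'$ and its complement are dense.

Take a non-trivial element of $F$ which preserves $Y'$ and is supported in $[010^N]$. It is the copy in that interval of some $g\in F$. The reduced tree-diagram of $g$ has a pair of branches $v\to v'$ with different last digits. Otherwise, two sibling leaves of one tree would correspond to consecutive leaves ending in $0$ and $1$ in the other tree, and such leaves are siblings too. Now $\chi(0^Nvw)=\chi(0^Nv'w)$ for all $w$. Taking all $w$ of length $j-1$ contradicts the minimality of $j$.
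\end{proof}

\section{Subgroups defined by finite automata}

The automaton of $M(P)$ can be computed for every presentation $P$ with at least as many relators as generators, whatever group it presents. We combine this with the trick of adding trivial relators, which Markov \cite{Markov} used for $4$-manifolds.

\begin{Theorem}\label{t:und}
There is a number $n$ and a computable sequence of finite automata such that each of the corresponding closed subgroups of $F$ is either isomorphic to $F_n$ or not finitely generated, and no algorithm decides which case occurs.
\end{Theorem}

\begin{proof}
Let $A$ be a finitely presented group with undecidable word problem. The Adian--Rabin construction \cite{Miller} gives, for each word $w$, a presentation $P_w$ of a group $A_w$ which is trivial if $w=1$ in $A$ and contains $A$ otherwise. The numbers of generators and relators do not depend on $w$. Add to $P_w$ a fixed number of relators equal to $1$, at least as many as there are generators, and enough to make $V\ge4$. Put $n=V+1$.

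Suppose that $A_w$ is trivial. By (E1) the added relators can be turned into the generators, and then all other relators into $1$. So $P_w$ is AC-equivalent to $S_n$, and $M(P_w)\cong F_n$ by Theorem \ref{t:Fn}.

Suppose that $A_w$ contains $A$. Then $A_w$ is not virtually cyclic, so $\la t\ra$ has infinite index in $A_w=\pi_1(\K(P_w)^\circ,0)$. For $p\in D$, take a finite binary tree in which $p$ is a subdivision point. The leaves to the left of $p$ spell a path $\ell v$, where $v$ may be empty. The coset $\la t\ra v$ in the fundamental groupoid does not depend on the tree, and it is constant on the orbits of $M(P_w)$.

Let $g\in A_w$. By Lemmas \ref{l:group} and \ref{l:KP}, $t\simeq vuv'$ for some padded loops $v,v'$ with $v$ representing $g$. This identifies the interval $[01]$ with an interval spelled by $vuv'$. The diagram $\Delta$, placed on the middle factor, gives an element of $M(P_w)$. The leftmost point of its support is a break point, and its coset is $\la t\ra gh$, where $h$ depends only on $\Delta$. So the break points of elements of $M(P_w)$ meet infinitely many orbits. In a finitely generated subgroup of $F$, every break point lies in the orbit of a break point of a generator. Hence $M(P_w)$ is not finitely generated.
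\end{proof}

\section{Open problems}\label{s:open}

\subsection{The isomorphism problem}

In Theorem \ref{t:und} the subgroups not isomorphic to $F_n$ are infinitely generated. For finitely generated subgroups we only have the reduction in Corollary \ref{c:ac}.

\begin{Problem}
Is the isomorphism problem decidable for finitely generated subgroups of $F$?
\end{Problem}

\subsection{The remaining maximal subgroups}

The proof of Proposition \ref{p:notF} distinguishes $F$ from the groups $M(P)$ by the stabilizers of almost invariant subsets of $D$.

\begin{Problem}
Which finitely generated maximal subgroups of $F$ acting minimally on $(0,1)$ are isomorphic to some $M(P)$ or $G(P)$? Are there infinitely many isomorphism classes of other ones?
\end{Problem}

\subsection{Unbalanced presentations}

By Lemma \ref{l:even} and Proposition \ref{p:iso}, an AC-class of presentations of the trivial group gives at most two groups $M(P)$ up to isomorphism.

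\begin{Problem}
Is $M(P)\cong M(P^-)$ for every unbalanced presentation $P$ of the trivial group?
\end{Problem}

\end{document}
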